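\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Boundary Behavior of Positive Solutions of the Sub-Riemannian Heat Equation in Smooth Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the Carleson estimate and the local comparison theorem hold in every smooth cylinder of a real-analytic equiregular sub-Riemannian space. This happens if and only if the second derived distribution is the whole tangent bundle and there are no abnormal curves of Goh type. In step three the absence of Goh curves is also equivalent to the elliptic boundary Harnack principle in all smooth domains. In the Engel group this principle holds in every bounded analytic domain and fails in a smooth convex one.

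\medskip
\noindent\textbf{Keywords} Boundary Harnack principle $\cdot$ Carleson estimate $\cdot$ Characteristic points $\cdot$ Goh curves

\noindent\textbf{MSC} 35K10 $\cdot$ 35H20 $\cdot$ 31B25 $\cdot$ 53C17
\end{abstract}

\section{Introduction}

Two positive solutions that vanish on the same piece of the boundary should vanish there at the same rate. This principle, on which Fatou theory rests, was established for elliptic operators in divergence form in Lipschitz domains in \cite{CFMS}, for the Laplacian in NTA domains in \cite{JK}, and for parabolic operators in \cite{FGS}. Capogna and Garofalo \cite{CG} proved it for sub-Laplacians, and Munive \cite{Mu} for the corresponding heat equations, in domains which are NTA for the Carnot--Carath\'eodory distance. Lierl and Saloff-Coste \cite{LS} treated the elliptic case in inner uniform domains.

These hypotheses do not follow from smoothness. Monti and Morbidelli \cite{MM} showed that $C^{1,1}$ domains are NTA in Carnot groups of step two, and gave a sufficient condition for the John property in step three. But whenever the step is at least three, there are smooth domains with a boundary point at infinite inner distance (Remark \ref{cusp}). As far as we know, it had not been decided in any such space whether the principle holds in all smooth domains.

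We study this question for the operators
\begin{equation}\label{op}
\mathcal L=-\sum_{i,j=1}^m X_i^*\big(a_{ij}(x,t)X_j\big)-\partial_t .
\end{equation}
Here $X_1,\dots,X_m$ are real-analytic, pointwise linearly independent vector fields on $\R^n$ satisfying H\"ormander's condition. The matrix $(a_{ij})$ is symmetric and measurable, with eigenvalues in $[\Lambda^{-1},\Lambda]$. Let $\D^2$ be the span of the fields $X_i$ and $[X_i,X_j]$. Our main result, Theorem \ref{main}, says that if $\D^2$ has constant rank, then \emph{the local comparison theorem holds in every bounded smooth cylinder if and only if
\begin{equation}\label{D}
\D^2+[\D^2,\D^2]=\R^n\quad\text{at every point}
\end{equation}
and there are no Goh curves.} These are abnormal curves of control theory whose covector annihilates $\D^2$; see Definition \ref{goh}.

Condition \eqref{D} is automatic in step three. There the absence of Goh curves is also necessary and sufficient for the elliptic boundary Harnack principle in all smooth domains, with no assumption on the rank of $\D^2$. Both alternatives occur. Generic distributions of rank at least three have no Goh curves \cite{CJT}, whereas the Engel group has them. For Carnot groups the criterion becomes an explicit condition on the Lie algebra (Corollary \ref{carnot}).

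Section 2 contains definitions and known interior estimates. In Section 3 we construct Harnack chains under \eqref{D}. A point at distance $\delta$ from the boundary needs at most $C/\delta$ balls to reach the interior. This rate corresponds to the borderline exponent $1/2$ for the twisted H\"older domains of Bass and Burdzy \cite{BB}, and by itself it is not enough.

The missing power is gained in Section 4, which is the main part of the proof. We show that a path which moves appreciably along the boundary can be perturbed into a much shorter Harnack chain leading inside, unless it is almost a Goh curve. Almost Goh curves are then excluded by an argument with ideals of analytic germs, modeled on Kohn's \cite{K}.

The Carleson estimate and the local comparison theorem follow in Section 5, by an iteration in the spirit of \cite{BB} and of De Silva and Savin \cite{DS}. No thickness of the complement is required. In Section 6 we construct the counterexamples, using the exponential weights of Agmon \cite{Ag} and Davies \cite{Da}, and complete the characterization.

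Finally, as in \cite{BB}, our constants depend on the sets involved, and no scale invariance is claimed. We leave open the elliptic problem when \eqref{D} fails and there are no Goh curves. The parabolic problem remains open only when there are no Goh curves and \eqref{D} fails solely at points where the rank of $\D^2$ drops.

\section{Preliminaries}

All estimates take place in a fixed bounded region and for small radii. Let $\Y$ be the list of the fields $X_i$ and $[X_i,X_j]$. Thus \eqref{D} says that $\Y$ and the brackets of pairs of its elements span $\R^n$. In particular it forces the step to be at most four.

A \emph{horizontal path of length $L$} is a solution of $\dot\gamma=\sum\omega_iX_i(\gamma)$ on an interval of length $L$, with a measurable control $|\omega|\le1$. A \emph{$\Y$-path} is defined in the same way from $\Y$. We write $d$ for the Carnot--Carath\'eodory distance of $X$, $B(x,r)$ for its balls, and $|x-y|$ for the Euclidean distance. By Nagel, Stein and Wainger \cite{NSW}, for some $Q>0$,
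\begin{equation}\label{doubling}
|x-y|\le Cd(x,y),\qquad |B(x,R)|\le C(R/r)^Q|B(x,r)|\quad(r\le R),
\end{equation}
and every $\Y$-path satisfies
\begin{equation}\label{half}
d(\gamma(s),\gamma(t))\le C|s-t|^{1/2}.
\end{equation}
Under \eqref{D}, their results applied to $\Y$ also give:
\begin{equation}\label{box}
\text{nearby points $x,y$ are joined by a $\Y$-path of length at most }C|x-y|^{1/2}.
\end{equation}
We denote by $|Xf|$ and $|X^2f|$ the Euclidean norms of the arrays $(X_if)$ and $(X_iX_jf)$.

\begin{definition}\label{goh}
A non-constant horizontal path $\gamma$ with control $\omega$ is a \emph{Goh curve} if there is a nowhere zero covector $\xi(s)$ along it such that
\begin{equation}\label{adjoint}
\dot\xi=-\sum_i\omega_i\,\xi\circ DX_i(\gamma)
\end{equation}
and $\xi(s)\big(Y(\gamma(s))\big)=0$ for all $s$ and all $Y\in\Y$.
\end{definition}

The next theorem is the Moser theory for \eqref{op}. It follows from \eqref{doubling} and Jerison's Poincar\'e inequality \cite{J}; see \cite{St,CCR}. Part (iii) is the weak Harnack inequality applied to $\sup w-w$.

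\begin{theorem}\label{moser}
The following hold, with constants that depend on $(a_{ij})$ only through $\Lambda$.
\begin{enumerate}
\item[(i)] Weak solutions are continuous. Non-negative subsolutions are locally bounded in terms of their $L^2$ norm.
\item[(ii)] If $u\ge0$ is a solution in $B(p,4r)\times(t-r^2,t+2r^2)$, then $u(x,t)\le Cu(y,t+r^2)$ for $x,y\in\overline B(p,r)$.
\item[(iii)] For each $\kappa>0$ there is $\vartheta<1$ with this property. Let $w\ge0$ be a subsolution in $B(p,4r)\times I$, $I=(t-2r^2,t+2r^2)$, which vanishes on $B(q,\kappa r)\times I$ for some ball $B(q,\kappa r)\subset B(p,r)$. Then $w\le\vartheta\sup w$ almost everywhere near $(p,t)$.
\end{enumerate}
\end{theorem}

Let $\Omega$ be a bounded smooth domain. A point of $\partial\Omega$ is \emph{characteristic} if all the $X_i$ are tangent to $\partial\Omega$ there. Let $W_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in the norm $\|f\|_2+\|Xf\|_2$. For an open set $V$, a solution $u$ in $(\Omega\cap V)\times I$ \emph{vanishes laterally} if $\phi u\in L^2_{\rm loc}(I;W_0(\Omega))$ for every $\phi\in C_c^\infty(V)$. Solutions which vanish continuously on $(\partial\Omega\cap V)\times I$ have this property, by Caccioppoli's inequality for $(\pm u-\epsilon)^+$.

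We use the following standard fact. Let $u$ vanish laterally, let $k\ge0$, let $B\subset V$ be open, and let $U$ be a union of components of $\Omega\cap B$. Then
\begin{equation}\label{ext}
(u-k)^+1_U\ \text{ is a subsolution in }B\times I.
\end{equation}
To see this, test the equation with $\phi1_U\min\{1,(u-k)^+/\epsilon\}$, where $0\le\phi\in C_c^\infty(B\times I)$, and let $\epsilon\to0$. In particular $u$ is locally bounded up to the lateral boundary.

\begin{definition}\label{LC}
We say that $\Omega$ has the \emph{local comparison property} if the following holds. Let $V$ be open with $\Omega\cap V$ connected, let $K\subset V$ be compact, $x_0\in\Omega\cap V$, $T>0$ and $\Lambda\ge1$. Then there is $C$ such that, for every operator \eqref{op} and all positive solutions $u,v$ in $(\Omega\cap V)\times(-3T,3T)$ which vanish laterally,
\begin{equation}\label{comparison}
u(x,t)\le Cu(x_0,2T),\qquad
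\frac{u(x,t)}{v(x,t)}\le C\,\frac{u(x_0,2T)}{v(x_0,-2T)}
\qquad(x\in\Omega\cap K,\ |t|\le T).
\end{equation}
\end{definition}

The first inequality is the Carleson estimate. By the \emph{boundary Harnack principle} we mean the second one for time-independent solutions of $\Delta_Xu=0$, where $\Delta_X=-\sum X_i^*X_i$.

\section{Estimates for Harnack chains in smooth domains}

In Sections 3--5 we assume \eqref{D}. We write $\Omega=\{\rho>0\}$, where $\rho$ is smooth and $d\rho\ne0$ on $\partial\Omega$.

\begin{lemma}\label{poly}
For $p\in\overline\Omega$ and small $R$,
\begin{equation}\label{markov}
R^4+\sup_{B(p,R)}\big(R|X\rho|+R^2|X^2\rho|\big)\le C\sup_{B(p,R/2)}|\rho|.
\end{equation}
Consequently there is $\kappa\in(0,1)$ such that $B(p,R)$ always contains a ball of radius $5\kappa R$ on which $\rho$ has no zero.
\end{lemma}

\begin{proof}
Let $N=\sum_{0\le|I|\le4}R^{|I|}|X_I\rho(p)|$, where $X_I=X_{i_1}\cdots X_{i_k}$. Since the step is at most four, $N\ge cR^4$. Repeated integration along horizontal paths bounds the left side of \eqref{markov} by $C(N+R^5)\le CN$.

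For the opposite bound, consider $\rho(e^{t_kX_{i_k}}\cdots e^{t_1X_{i_1}}p)$ for $|t_j|\le R/10$. It differs from its Taylor polynomial of degree four by $O(R^5)$, and the coefficient of $t_1\cdots t_k$ is $X_I\rho(p)$. Equivalence of norms on polynomials gives $N\le C\sup_{B(p,R/2)}|\rho|+CR^5$, and the last term can be absorbed.

For the final assertion, center the ball at a maximum point of $|\rho|$ on $\overline B(p,R/2)$.
\end{proof}

A \emph{chain with $N$ links} from $p_0$ to $p_N$ consists of points $p_i$ and small radii $r_i$ such that $B(p_i,4r_i)\subset\Omega$ and $d(p_i,p_{i+1})\le r_i$ for $i<N$. Its \emph{duration} is $\sum r_i^2$. It \emph{stays in} a set if all the balls $B(p_i,4r_i)$ do.

\begin{lemma}\label{follow}
Let $0<H\le h$ and let $\sigma>0$ be small. Call $x$ an \emph{outlet} if $\rho(x)\ge h$ or $|X\rho(x)|\ge2h/\sigma$. Let $\gamma$ be a path in $\{\rho\ge H\}$ made of $N_0$ arcs, some horizontal, of total length $L_1$, and the others $\Y$-paths, of total length $L_2$. Suppose that $|X^2\rho|\le h/\sigma^2$ within $d$-distance $2\sigma$ of $\gamma$.

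Then there is a chain from the initial point of $\gamma$ which ends in $\{\rho\ge h\}$ if $\gamma$ contains an outlet, and at the endpoint of $\gamma$ otherwise. It stays within $d$-distance $2\sigma$ of $\gamma$, its radii are at most $\sigma$, and the number of its links is at most
\begin{equation}\label{cost}
C(h/H)^2\big(N_0+L_1/\sigma+L_2/\sigma^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $b\ge2h/\sigma$ and $r=H/(16b)$. Suppose that $x$ is within distance $\sigma$ of $\gamma$, that $\rho(x)\ge H$, and that $|X\rho(x)|\le2b$. On $B(x,4r)$ we then have $|X\rho|\le3b$, and so $\rho\ge H-12br>0$.

Up to the first outlet use this with $b=2h/\sigma$, so that $r=\sigma H/(32h)$. One link covers a horizontal arc of length $r$ or, by \eqref{half}, a $\Y$-arc of length $cr^2$. This gives \eqref{cost}.

If the first outlet $x$ has $\rho(x)<h$, put $b=|X\rho(x)|$ and follow the field $b^{-1}\sum X_i\rho(x)X_i$ for time $2h/b\le\sigma$. Along the way $X\rho$ changes by at most $h/\sigma\le b/2$. Hence $\rho$ increases at rate at least $b/2$ and reaches $h$. This takes at most $Ch/H$ further links.
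\end{proof}

\begin{lemma}\label{climb}
Let $h_1$ be small and $0<\rho(p)<h_1$. There is a chain from $p$ to $\{\rho\ge h_1\}$ with at most
\[
C\big(|X^2\rho(p)|\,\rho(p)^{-1/2}+\rho(p)^{-1/6}\big)
\]
links. Its duration is at most $Ch_1^{1/2}$, and it stays within Euclidean distance $Ch_1^{1/3}$ of $p$.
\end{lemma}

\begin{proof}
Let $\rho(x)=h\in(0,h_1)$. We first find a $\Y$-path from $x$, of length at most $h^{1/2}$, which lies in $\{\rho\ge h/2\}$ and ends in $\{\rho\ge(1+c)h\}$. If $|Y\rho(x)|\ge h^{1/2}$ for some $Y\in\Y$, follow $\pm Y$ for a small multiple of $h^{1/2}$. Otherwise join $x$ to $x+c_1h\nabla\rho(x)$ by \eqref{box}, with $c_1$ small. Along this path $|Y\rho|\le2h^{1/2}$ for all $Y$, so $\rho$ changes by at most $Cc_1^{1/2}h$.

Starting from $p$, we repeatedly turn these paths into chains. At height $h$ we apply Lemma \ref{follow} with the heights $h/2$ and $(1+c)h$, and with
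\[
\sigma^2=\frac{h}{C_1(\mu+h^{1/3})},\qquad \mu=|X^2\rho(p)|,\quad C_1\ge1.
\]
Since $\sigma\le h^{1/3}$ and the heights increase at least geometrically, the stage at height $h$ takes place within Euclidean distance $Ch^{1/3}$ of $p$, with $C$ independent of $C_1$. There $|X^2\rho|\le\mu+Ch^{1/3}$, so the hypothesis of Lemma \ref{follow} holds if $C_1$ is large. This stage has at most
\[
C(1+h^{1/2}/\sigma^2)\le C(\mu h^{-1/2}+h^{-1/6})
\]
links, and its duration is at most $Ch^{1/2}$. Summing over the stages proves the lemma.
\end{proof}

Fix $\tau\in(0,1)$. Choose $h_1$ so that the chains of Lemma \ref{climb} have duration at most $\tau/2$ and stay within Euclidean distance $\tau/2$ of their initial point. For large $M$, let $E_M$ be the set of $q\in\Omega$ that are joined to $\{\rho\ge h_1\}$ by a chain which has at most $C_0M$ links, has duration at most $\tau$, and stays within Euclidean distance $\tau$ of $q$.

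\begin{lemma}\label{EM}
The constant $C_0$ can be chosen so that, for large $M$:
\begin{enumerate}
\item[(i)] $q\in E_M$ if $q$ is joined to $\{\rho\ge M^{-2}\}$ by a chain of at most $M$ links, with radii at most $1/M$, which stays within Euclidean distance $\tau/4$ of $q$;
\item[(ii)] if $q\notin E_M$, $B(q,4\delta)\subset\Omega$ and $M^{-3/2}\le\delta\le1/M$, then $\max_{\overline B(q,\delta)}\rho\ge\delta^4M^2$;
\item[(iii)] $q\in E_M$ whenever $B(q,4/M)\subset\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
From a point with $\rho\ge M^{-2}$, Lemma \ref{climb} needs at most $CM$ links. This gives (i).

In (ii), let $q^*$ be a maximum point. It is joined to $q$ by one link. By \eqref{markov}, $\rho(q^*)\ge c\delta^4$ and $|X^2\rho(q^*)|\le C\rho(q^*)/\delta^2$. The chain of Lemma \ref{climb} from $q^*$ therefore has at most $C(\rho(q^*)^{1/2}\delta^{-2}+\delta^{-2/3})$ links. If $\rho(q^*)<\delta^4M^2$, this is at most $CM$, and then $q\in E_M$.

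Part (iii) follows from (i) and from (ii) with $\delta=1/M$.
\end{proof}

\section{Goh Curves and the Trapping Estimate}

For a control $|\omega|\le1$ on a compact interval $J$ of length at most one, put
\[
D(J)=\max_{s,t\in J}\Big|\int_s^t\omega\Big|.
\]
This quantity is monotone and continuous in $J$. If $\dot\zeta=\sum\omega_iW_i(\zeta)$, where the $W_i$ are smooth and $\zeta$ remains in a compact set, then an integration by parts gives
\begin{equation}\label{osc}
\operatorname{diam}\zeta(J)\le CD(J).
\end{equation}

\begin{lemma}\label{loj}
Let $W_1,\dots,W_m$ be analytic vector fields and $f$ an analytic vector-valued function on an open subset of a Euclidean space. Suppose that $\{f=0\}$ contains no trajectory of $\dot\zeta=\sum\omega_iW_i(\zeta)$ with an analytic, nowhere zero control. Then for each compact subset there are $c>0$ and $k\ge2$ such that every trajectory in that subset, with $|\omega|\le1$ and $|J|\le1$, satisfies
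\[
\max_J|f(\zeta)|\ge cD(J)^k.
\]
\end{lemma}

\begin{proof}
Otherwise there are trajectories $\zeta_j$ with $\max|f(\zeta_j)|<(D(J_j)/j)^j$. Restrict $\zeta_j$ to a subinterval on which $D$ has the value $D_j=D(J_j)/j$. Then $0<D_j\to0$ and $\max|f(\zeta_j)|\le D_j^j$. By \eqref{osc} we may assume that the trajectories converge to a point $\zeta_0$.

Let $\mathcal I$ be the set of analytic germs $\phi$ at $\zeta_0$ such that $\max|\phi(\zeta_j)|=O(D_j^N)$ for every $N$. It is a proper ideal which contains the components of $f$. The ring of germs is Noetherian, so $\mathcal I$ has generators $\phi_1,\dots,\phi_p$. Let $Z$ be their common zero set. If a germ $\phi$ vanishes on $Z$, the \L ojasiewicz inequality \cite{BM} gives $|\phi|^N\le C\sum|\phi_l|$ near $\zeta_0$ for some $N$. Hence $\phi\in\mathcal I$.

We claim that every $m\times m$ minor of the matrix $(W_i\phi_l)$ belongs to $\mathcal I$. Suppose that a square submatrix $P$, corresponding to a list $\tilde\phi$ of $m$ generators, has $\det P\notin\mathcal I$. Then for some $N$ and infinitely many $j$, we have $|\det P|\ge D_j^N$ at some point of $\zeta_j$. Take a subinterval $J'$ containing that point, with $D(J')=D_j^{N+1}$. By \eqref{osc}, $|\det P|\ge D_j^N/2$ on $J'$ for large $j$. There $\omega=P^{-1}\frac{d}{ds}\tilde\phi(\zeta_j)$, and integration by parts yields
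\[
D_j^{N+1}\le CD_j^{-2N}\max|\tilde\phi(\zeta_j)|.
\]
This contradicts the definition of $\mathcal I$, and proves the claim.

Let $r<m$ be the largest size of a minor $\delta\notin\mathcal I$, where the minor of size zero is $1$. Adjoin one more field to the $r$ fields that occur in $\delta$. Expansion by cofactors gives germs $b_i$, one of them equal to $\pm\delta$, such that each $\sum_ib_iW_i\phi_l$ is zero or, up to sign, a minor of size $r+1$. Thus $W=\sum b_iW_i$ satisfies $W\phi_l\in\mathcal I$ for all $l$.

Along an integral curve of $W$ the functions $\phi_l$ solve a homogeneous linear system, so $Z$ is invariant under $W$. Since $\delta\notin\mathcal I$, there are points of $Z$ arbitrarily near $\zeta_0$ at which $\delta\ne0$. A short integral curve of $W$ through such a point contradicts the hypothesis.
\end{proof}

We apply Lemma \ref{loj} to the system for $\zeta=(\gamma,\xi)$ in Definition \ref{goh}, on $\{\xi\ne0\}$, with $f=(\xi(Y))_{Y\in\Y}$. A Goh curve violates the conclusion. Therefore:
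\begin{equation}\label{analytic}
\text{if there is a Goh curve, then there is an analytic one with nowhere zero velocity.}
\end{equation}

For the rest of this section and in Section 5 we assume, besides \eqref{D}, the following condition.

\medskip
\noindent\textbf{(G)} \emph{Either there are no Goh curves, or $\partial\Omega$ is analytic and no Goh curve consists of characteristic points of $\partial\Omega$.}
\medskip

In the second case we take $\rho$ analytic near $\partial\Omega$, and we add $\rho$ and the $X_i\rho$ to the components of $f$. In both cases Lemma \ref{loj} gives $k\ge2$ such that
\begin{equation}\label{nongoh}
\max_J\Big(|\rho(\gamma)|+|X\rho(\gamma)|+\sum_{Y\in\Y}|\xi(Y(\gamma))|\Big)\ge cD(J)^k
\end{equation}
for horizontal paths near $\partial\Omega$ and solutions of \eqref{adjoint} with $|\xi|$ in a fixed compact subinterval of $(0,\infty)$.

We now fix the parameters
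\begin{equation}\label{param}
\theta=\tfrac12k^{-n-1},\qquad \alpha=\frac{\theta}{40(Q+4)},\qquad
\eta=M^{-\alpha},\qquad G=\eta^{-40},\qquad \ell=G^{-Q-3}.
\end{equation}
They satisfy $G\le M^{1/8}$, $\ell M\ge M^{1/2}$ and $M^{-\theta}/\ell=1/G$.

The next result says that near a point outside $E_M$ one cannot travel efficiently. Its hypotheses trivially give the bound $C\ell$, and it improves this by the factor $G$.

\begin{proposition}\label{trap}
Let $M$ be large, $q\notin E_M$ and $B(q,4\eta/M)\subset\Omega$. Let $\beta$ be a continuous path in $\Omega$ which starts at $q$ and consists of at most $\ell M$ arcs, each contained in a ball of radius $4/(\kappa M)$. Then the endpoint of $\beta$ is within Euclidean distance $CM^{-\theta}$ of $q$.
\end{proposition}

\begin{proof}
Put $h=M^{-2}$, $H=h/G$ and $\sigma=c_0/M$. Here $c_0\le1$ is so small that $|X^2\rho|\le h/\sigma^2$ near $\overline\Omega$. Outlets refer to these values of $h$ and $\sigma$.

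Call a point \emph{reachable} if there is a chain from $q$ to it with $O(\eta M)$ links and radii at most $1/M$. We shall concatenate only a bounded number of such chains. They stay within distance $O(\eta)$ of $q$. By Lemma \ref{EM}(i), no point with $\rho\ge h$ is reachable. Lemma \ref{follow} therefore gives the following rule.

\medskip
\noindent$(*)$ \emph{If a path starts at a reachable point and its bound \eqref{cost} is $O(\eta M)$, then it contains no outlet and its endpoint is reachable.}
\medskip

\emph{Step 1: a small lift.}
By Lemma \ref{EM}(ii) there is $q^*\in\overline B(q,\eta/M)$ with $\rho(q^*)\ge\eta^4h$. It is reachable, and by $(*)$ it is not an outlet. In this step we use Lemma \ref{follow} with $\eta^4h/2$ in place of $H$.

We have $|Y\rho(q^*)|\le\eta^{-10}/M$ for every $Y\in\Y$. Otherwise, following $\pm Y$ for time $2\eta^{10}/M$ would increase $\rho$ monotonically by at least $h$. The bound \eqref{cost} would be $C\eta^{-8}(1+\eta^{10}M)=O(\eta M)$, contrary to $(*)$.

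Let $v_0=8H\nabla\rho(q^*)/|\nabla\rho(q^*)|^2$. By \eqref{box}, $q^*$ is joined to $q^*+v_0$ by a $\Y$-path of length at most $C\eta^{20}/M$. Along it $\rho$ changes by at most $C\eta^{10}h$, so $\rho\ge\eta^4h/2$. By $(*)$, $q^*+v_0$ is reachable.

\medskip
\emph{Step 2: a horizontal replacement for $\beta$.}
Add an initial arc in $\overline B(q,\eta/M)$, so that $\beta$ starts at $q^*$. Stop $\beta$ at the first point, if there is one, where $\rho=2h$ or $|X\rho|=4h/\sigma$. Let $r=\sigma/(15G)$. For $x$ on the stopped path,
\[
|X\rho|\le5h/\sigma\quad\text{and}\quad|\rho-\rho(x)|\le H\qquad\text{on }B(x,3r).
\]
By \eqref{doubling}, each arc is covered by at most $CG^Q$ balls of radius $r$ centered on it. The arc is connected, so its endpoints can be joined by a horizontal path through the centers of successively intersecting balls, each used at most once. We obtain a horizontal path $\gamma:[0,L]\to\R^n$ from $q^*$ to the endpoint of the stopped path, with
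\begin{equation}\label{gamma}
L\le C\ell MG^Qr\le CG^{-4},\qquad -H\le\rho(\gamma)\le3h,\qquad |X\rho(\gamma)|\le C/M.
\end{equation}

Let $\omega$ be its control, and let $\Phi_s$ be the flow of $\sum\omega_i(s)X_i$ from time $0$. Near $q^*$ the maps $\Phi_s$ and their inverses are uniformly bounded in $C^2$, and $D\Phi_s=I+O(L)$. Define
\[
\lambda_s=d(\rho\circ\Phi_s)(q^*),\qquad Y_s=D\Phi_s(q^*)^{-1}Y(\gamma(s))\quad(Y\in\Y).
\]
Then for $0\le s\le L$ and small $v\in\R^n$,
\begin{equation}\label{height}
\rho(\Phi_s(q^*+v))\ge-H+\lambda_s(v)-C|v|^2,\qquad \lambda_s(v_0)\ge6H.
\end{equation}
In particular the path $\Phi_s(q^*+v_0)$ lies in $\{\rho\ge H\}$. Its bound \eqref{cost} is $CG^2(1+LM)=O(\eta M)$. Its endpoint is within Euclidean distance $CH$ of $\gamma(L)$, and would be an outlet if $\beta$ had been stopped. By $(*)$, $\beta$ was not stopped.

In view of \eqref{osc}, it remains to prove that $D([0,L])<M^{-\theta}$. Suppose the contrary. We shall climb to height $h$ by going back and forth along $\gamma$ and inserting very small displacements along the fields of $\Y$.

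\medskip
\emph{Step 3: a direction of ascent.}
For a compact interval $J\subset[0,L]$ put
\[
g(J)=\max\{|\lambda_s(Y_t)|:\ s,t\in J,\ Y\in\Y\}.
\]
For fixed $s$, the covector $\xi(t)=\lambda_s\circ D\Phi_t(q^*)^{-1}$ solves \eqref{adjoint} and has norm comparable to one. It satisfies $\xi(t)(Y(\gamma(t)))=\lambda_s(Y_t)$. Hence \eqref{nongoh} and \eqref{gamma} give
\begin{equation}\label{glower}
g(J)\ge cD(J)^k-C/M.
\end{equation}

We define intervals $[0,L]=J_1\supset\dots\supset J_{n+2}$ and vectors $v_1,\dots,v_{n+1}$. Given $J_j$, let $(s_j,t_j,Y^j)$ realize $g(J_j)$, and set
\[
v_j=Y^j_{t_j}\big/\lambda_{s_j}(Y^j_{t_j}).
\]
Choose $J_{j+1}\subset J_j$ containing $s_j$, with $D(J_{j+1})=\min\{D(J_j),c_2g(J_j)\}$. By \eqref{osc} applied to $(\gamma(s),D\Phi_s(q^*))$, the oscillation of $\lambda_s$ on any $J$ is at most $CD(J)$. For a small fixed $c_2$ we thus have
\begin{equation}\label{nested}
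|\lambda_s(v_j)|\le1\quad(s\in J_j),\qquad \lambda_s(v_j)\ge\tfrac12\quad(s\in J_{j+1}).
\end{equation}
By \eqref{glower} and induction,
\begin{equation}\label{gj}
g(J_j)\ge cM^{-\theta k^j}\ge cM^{-1/2}\qquad(j\le n+1).
\end{equation}

The $n+1$ vectors $v_j$ satisfy a non-trivial relation $\sum\nu_jv_j=0$. Choose $i$ to maximize $5^{-j}|\nu_j|$, and normalize so that $\nu_i=1$. Then $|\nu_j|\le5^{j-i}$ for all $j$. Put $J=J_{i+1}$ and
\begin{equation}\label{w}
w=\sum_{1\le j\le i}\nu_jv_j=-\sum_{j>i}\nu_jv_j.
\end{equation}
The first expression and \eqref{nested} give
\begin{equation}\label{ascent}
\lambda_s(w)\ge\tfrac12-\sum_{l\ge1}5^{-l}=\tfrac14\qquad(s\in J).
\end{equation}
The second expression shows that $w$ can be produced by displacements made at times in $J$.

\medskip
\emph{Step 4: the climb.}
Consider pairs $(s,v)$ and two kinds of moves: vary $s$ with $v$ fixed, or move $v$ along a line parallel to some $Y_s$ with $s$ fixed. Start at $(0,v_0)$ and move $s$ into $J$.

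Suppose that $s\in J$ and that $\lambda_t(v)\ge b$ for all $t\in J$. Initially this holds with $b=6H$. Let $a=5^{-n-1}b/2$. For $j=i+1,\dots,n+1$ in this order, move $s$ to $t_j$ and then add $-a\nu_jv_j$ to $v$. Once the move with index $j$ has begun, $s$ remains in $J_j$ for the rest of this cycle. By \eqref{nested}, throughout the cycle the current pair satisfies
\[
\lambda_s(v)\ge b-a\sum_{j>i}|\nu_j|\ge b/2\ge3H.
\]
At the end of the cycle $v$ has become $v+aw$. By \eqref{ascent} we may replace $b$ by $(1+5^{-n-1}/8)b$ and repeat. We stop when $b$ first exceeds $3h$, which happens after $O(\log G)$ cycles.

The total variation of $s$ is at most $CL\log G$. By \eqref{gj}, and since the values of $b$ form a geometric sequence, the absolute values of the coefficients of the vectors $Y_s$ add up to at most $ChM^{1/2}=CM^{-3/2}$.

Now perform the same moves in $\R^n$, starting from $q^*+v_0$. A move of the first kind follows $\sum\omega_l(s)X_l$ forward or backward. A move of the second kind follows $Y$ for a time equal to the coefficient of $Y_s$. Write the current point as $\Phi_s(q^*+\tilde v)$. Moves of the first kind leave $\tilde v$ fixed. During a move of the second kind, $\tilde v$ follows the pullback of $Y$ by $\Phi_s$, which equals $Y_s+O(|\tilde v|)$. Hence, at all times,
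\[
|\tilde v|\le CM^{-3/2},\qquad |\tilde v-v|\le CM^{-3}.
\]
Since $M^{-3}=o(H)$, \eqref{height} shows that this path lies in $\{\rho\ge H\}$ and ends in $\{\rho\ge h\}$. Its bound \eqref{cost} is
\[
CG^2\big((1+LM)\log G+M^{1/2}\big)=O(\eta M),
\]
by \eqref{param} and \eqref{gamma}. This contradicts $(*)$.
\end{proof}

\section{Carleson Estimate and Local Comparison Theorem}

Comparing a point of $E_M$ with the interior costs a factor $e^{CM}$. We now prove a decay estimate which beats this factor. Put $\epsilon=\alpha/3$.

\begin{lemma}\label{decay}
Let $M$ be large, $p\in\Omega$ and $\mathcal N=\{|x-p|\le M^{-\epsilon},\ |t-t_0|\le M^{-\epsilon}\}\subset V\times I$. Let $w$ be a solution in $(\Omega\cap V)\times I$ which vanishes laterally, extended by zero. Suppose that $b\ge0$ and that $w\le b$ on $\mathcal N\cap(E_M\times\R)$. Then
\[
(w-b)^+(p,t_0)\le\exp(-M^{1+\epsilon})\sup_{\mathcal N}(w-b)^+.
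\]
\end{lemma}

\begin{proof}
Let $R_1=1/(\kappa M)$ and $R_0=\eta R_1$. For $x\in\Omega$, let $U(x,R)$ be the component of $\Omega\cap B(x,4R)$ that contains $x$. Put $R(x)=R_0$ if $B(x,R_0)$ contains a ball of radius $\kappa R_0$ disjoint from $U(x,R_0)\setminus E_M$. Otherwise put $R(x)=R_1$.

In either case $B(x,R(x))$ contains a ball of radius $\kappa R(x)$ disjoint from $U(x,R(x))\setminus E_M$. For the radius $R_1$ this follows from Lemmas \ref{poly} and \ref{EM}(iii). Moreover, if $R(x)=R_1$, then
\begin{equation}\label{long}
\text{there is }q\in U(x,R_0)\setminus E_M\text{ with }B(q,4\eta/M)\subset\Omega.
\end{equation}
Indeed, let $B(q_0,5\eta/M)\subset B(x,R_0)$ be given by Lemma \ref{poly}. Then $B(q_0,\eta/M)$ must meet $U(x,R_0)\setminus E_M$, and so $\rho>0$ on $B(q_0,5\eta/M)$.

Let $N=\lceil M^{1+\alpha/2}\rceil$. Consider any sequence of at most $N$ steps with $p_0=p$ and $p_{j+1}\in U(p_j,R(p_j))$. Read it from the beginning. Whenever a point with $R(p_j)=R_1$ is met, group the next $\lfloor\ell M\rfloor-1$ steps, or all the remaining ones if fewer are left, into a block. By \eqref{long} and Proposition \ref{trap}, each block moves the point by at most $CM^{-\theta}$. Each of the other steps moves it by at most $C\eta/M$. Therefore
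\begin{equation}\label{drift}
|p_j-p|\le CN\frac\eta M+C\frac N{\ell M}M^{-\theta}\le CM^{-\alpha/2}\qquad(j\le N).
\end{equation}

Let $z=(w-b)^+$, and assume that $z(p,t_0)>0$. Apply Theorem \ref{moser}(iii) to $z1_{U(p_j,R(p_j))}$, which is a subsolution by \eqref{ext}. We obtain successively points $p_{j+1}\in U(p_j,R(p_j))$ and times $t_{j+1}$ with
\[
|t_{j+1}-t_j|\le2R_1^2,\qquad z(p_j,t_j)\le\vartheta^{1/2}z(p_{j+1},t_{j+1}).
\]
By \eqref{drift}, and since $NR_1^2=o(M^{-\epsilon})$, all the cylinders used in the first $N$ steps lie in $\mathcal N$. Finally, $\vartheta^{N/2}\le\exp(-M^{1+\epsilon})$ for large $M$.
\end{proof}

\begin{theorem}\label{positive}
Assume \eqref{D}, and let $\Omega$ be a bounded smooth domain satisfying {\rm(G)}. Then $\Omega$ has the local comparison property.
\end{theorem}

\begin{proof}
Let $V,K,x_0,T,u,v$ be as in Definition \ref{LC}, normalized by $u(x_0,2T)=v(x_0,-2T)=1$. Choose $\tau<\min\{1,T/3\}$ so that the closed Euclidean $3\tau$-neighborhood of $K$ lies in $V$. Define $E_M$ with this $\tau$, and put
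\[
\Psi(a)=\{x\in\Omega:\operatorname{dist}(x,K)\le a\}\times[-T-a,T+a].
\]
For points of $\Psi(\tau)$, the chains which define $E_M$ end in a fixed compact subset of the connected set $\Omega\cap V$. Theorem \ref{moser}(ii) therefore gives
\begin{equation}\label{harnack}
u\le e^{CM},\qquad v\ge e^{-CM}\qquad\text{on }\Psi(\tau)\cap(E_M\times\R).
\end{equation}
Let $M_j=2^jM_0$, where $M_0$ is so large that Lemma \ref{decay} applies and $\sum M_j^{-\epsilon}\le\tau/2$. Put $e_j=\sum_{i<j}M_i^{-\epsilon}$.

Let $S_j$ be the supremum of $u$ on $\Psi(\tau/2+e_j)$. Lemma \ref{decay} and \eqref{harnack} give
\[
S_j\le e^{CM_j}+\exp(-M_j^{1+\epsilon})S_{j+1}.
\]
The sequence $S_j$ is bounded, because $u$ is bounded on $\Psi(\tau)$. Iteration yields the Carleson estimate
\[
S_0\le e^{CM_0}+\sum_{j\ge1}\exp(CM_j-M_{j-1}^{1+\epsilon})\le C'.
\]

Next put $A_0=0$ and define
\[
b_j=\sup_{\Psi(\tau/2-e_j)}(u-A_jv)^+,\qquad A_{j+1}=A_j+e^{CM_j}b_j.
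\]
The solution $u-A_{j+1}v$ is at most $b_j$ on $\Psi(\tau/2-e_j)$. By \eqref{harnack} it is non-positive on the part of this set where $x\in E_{M_j}$. Lemma \ref{decay} gives $b_{j+1}\le\exp(-M_j^{1+\epsilon})b_j$. Since $b_0=S_0\le C'$, we conclude that $b_j\to0$ and that $\sup_jA_j\le C''$, with $C''$ independent of $u$ and $v$. Hence $u\le C''v$ on $\Psi(0)$.
\end{proof}

\section{Counterexamples and the Characterization}

The counterexamples come from functions that are almost first integrals of $X$.

\begin{lemma}\label{integral}
Let $(y,x)$ be local coordinates, where $y$ may be absent, and let $z$ be a linear function of $x$. Let $W_i$ be linearly independent smooth fields with $W_iy=0$. Suppose that $W_iz=[W_i,W_j]z=0$ on $\{x=0\}$. Then there is a smooth $F=z+O(|x|^2)$ with $W_iF=O(|x|^2)$ for all $i$.
\end{lemma}

\begin{proof}
Write $W_iz=l_i(y)\cdot x+O(|x|^2)$ and $e_i(y)=W_i(y,0)$. The bracket condition says that $l_i\cdot e_j=l_j\cdot e_i$. Completing the $e_i$ to a smooth basis, we find a smooth symmetric matrix $S(y)$ with $Se_i=l_i$. Take $F=z-\frac12x\cdot S(y)x$.
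\end{proof}

\begin{remark}\label{cusp}
If $\D^2(0)\ne\R^n$, the lemma gives $F$ with $F(0)=0$, $dF(0)\ne0$ and $XF=O(|x|^2)$. In the smooth domain $\{F>|x|^2\}$, $|X\log F|$ is bounded near $0$. No horizontal path of finite length in this domain tends to $0$. Thus in every space of step at least three there are smooth domains that are neither NTA, nor John, nor inner uniform.
\end{remark}

\begin{theorem}\label{gohfail}
If there is a Goh curve, then the boundary Harnack principle for $\Delta_X$ fails in some bounded smooth domain.
\end{theorem}

\begin{proof}
\emph{The domain.}
By \eqref{analytic} we may take the curve smooth and regular. Extend its velocity locally to a horizontal field $W_1=\sum b_iX_i$. Choose coordinates $(y,x)\in\R\times\R^{n-1}$ in which $W_1=\partial_y$ and the curve is $\{x=0\}$.

Since $\xi$ annihilates the $X_i$, \eqref{adjoint} says that $\xi$ is transported by the flow of $W_1$. So $\xi$ is constant in these coordinates. After normalization, $\xi=dz$ with $z=x\cdot e$ and $|e|=1$. Complete $W_1$ to a horizontal frame $W_1,\dots,W_m$ with $W_iy=0$ for $i\ge2$. Apply Lemma \ref{integral} to $W_2,\dots,W_m$. As $\partial_yF=O(|x|^2)$ too, we get
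\begin{equation}\label{F}
F=z+O(|x|^2),\qquad |XF|\le C|x|^2.
\end{equation}
Let $\rho=F-|x|^2$, and let $\Omega$ be any bounded smooth domain which agrees with $\{\rho>0\}$ near $0$. Near $0$ we have $W_2^2\rho\le-c$, and $|XF|\le CF$ in $\Omega$.

Choose a small flow box $\mathcal B$ of $W_2$ around $0$, so thin that $\rho<0$ on its two ends. An integral line of $W_2$ which meets $\Omega\cap\mathcal B$ does so in an interval, on which $F$ is comparable to a constant $F_0$. By the concavity of $\rho$ and the bound $\rho\le F$, this interval has length at most $CF_0^{1/2}$. The one-dimensional Poincar\'e inequality and Fubini's theorem give
\begin{equation}\label{hardy}
\int_{\Omega\cap\mathcal B}\frac{\phi^2}{F}\le C\int_\Omega|X\phi|^2\qquad(\phi\in W_0(\Omega)).
\end{equation}

\emph{The solutions.}
Put $p_h(y)=(y,he)$. Fix a small $b>0$, to be chosen below, and let $h\to0$. Let $0\le\phi_h\le1$ be a smooth bump supported in the coordinate ball of radius $h/4$ about $p_h(b)$, equal to $1$ on the concentric half ball, and such that $f_h=|\Delta_X\phi_h|\le Ch^{-2}$. Let $u_h\in W_0(\Omega)$ solve $-\Delta_Xu_h=f_h$. By the maximum principle $u_h\ge\phi_h$ and $u_h>0$.

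Let $V\subset\{|y|<b/2\}$ be a neighborhood of $0$ with $\Omega\cap V$ connected, and fix $x_0\in\Omega\cap V$. Then $u_h$ is a solution in $\Omega\cap V$ which vanishes laterally.

\emph{A lower bound.}
The line $p_h(y)$ is horizontal. On it $\rho=h+O(h^2)$ and $|X\rho|\le Ch$. Hence the balls of radius $ch^{1/2}$ centered on it lie in $\Omega$. Let $r=c'h^{1/2}$ with $c'$ small. Suppose that $u_h\ge a$ on a ball of radius at most $r$ centered on the line. Theorem \ref{moser}(iii), applied to $(a-u_h)^+$, gives $u_h\ge(1-\vartheta)a$ on the double ball. We start from $u_h\ge1$ on $B(p_h(b),ch)$, enlarge the radius to $r$, and then move along the line. This gives
\begin{equation}\label{lower}
u_h(p_h(0))\ge h^C\exp(-C_1bh^{-1/2}),
\end{equation}
with $C_1$ independent of $b$.

\emph{An upper bound.}
Let $0\le\chi\in C_c^\infty(\mathcal B)$ equal $1$ near $0$, and put $\psi=\delta\chi(F+h)^{-1/2}$ in $\Omega$. Then $|X\psi|\le C\delta F^{-1/2}1_{\mathcal B}$. Testing the equation with $e^{-2\psi}u_h$ gives
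\[
\int_\Omega|X(e^{-\psi}u_h)|^2-\int_\Omega|X\psi|^2e^{-2\psi}u_h^2=\int_\Omega f_he^{-2\psi}u_h.
\]
For a small fixed $\delta$, the second term is absorbed by \eqref{hardy}. The Poincar\'e inequality in $W_0(\Omega)$ then gives $\|e^{-\psi}u_h\|_2\le C\|e^{-\psi}f_h\|_2$. On the support of $f_h$ we have $\psi\ge c_1h^{-1/2}$, with $c_1$ independent of small $b$. Near $x_0$, $\psi$ is bounded independently of $h$. By Theorem \ref{moser}(i),
\begin{equation}\label{upper}
u_h(x_0)\le C(x_0)h^{-2}\exp(-c_1h^{-1/2}).
\end{equation}

Choose $b<c_1/C_1$. Then $u_h(p_h(0))/u_h(x_0)\to\infty$, while $p_h(0)\to0$. Let $v$ be one fixed member of the family $u_h$. It is bounded near $0$. Hence both inequalities in \eqref{comparison} fail when $K$ is a compact neighborhood of $0$ in $V$.
\end{proof}

\begin{theorem}\label{Dfail}
Suppose that \eqref{D} fails at a point near which $\D^2$ has constant rank. Then there is a bounded smooth domain in which both inequalities \eqref{comparison} fail for $\Delta_X-\partial_t$, for all small $T$.
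\end{theorem}

\begin{proof}
Take the point as the origin, with linear coordinates such that $X_i(0)=\partial_i$. Let $z=x\cdot e$, $|e|=1$, be such that $dz$ annihilates $\D^2+[\D^2,\D^2]$ at $0$. Lemma \ref{integral}, applied to a frame of $\D^2$, gives $F_0=z+O(|x|^2)$ with $YF_0=O(|x|^2)$ for all $Y\in\Y$.

Write $X_iF_0=q_i+O(|x|^3)$, with quadratic forms $q_i$. Since $[X_i,X_j]F_0=O(|x|^2)$, we have $\partial_iq_j=\partial_jq_i$ for $i,j\le m$. So there is a cubic form $P$ with $\partial_iP=q_i$ for $i\le m$. The function $F=F_0-P$ satisfies $XF=O(|x|^3)$.

Let $\Omega$ be a bounded smooth domain which agrees with $\{F>|x|^2\}$ near $0$. There $|XF|\le CF^{3/2}$. Let $\chi$ be a cutoff with small support, equal to $1$ near $0$, and put $\psi=\chi(F+h)^{-1/2}$. In $\Omega$, $F$ is bounded below on the support of $X\chi$. Thus $|X\psi|\le C_1$ in $\Omega$, uniformly in $h$.

Let $r=ch^{1/2}$ with $c$ small. As before, $B_h=B(he,r)\subset\Omega$, and $\psi\ge c_1h^{-1/2}$ on $B_h$. Let $\phi_h$ be $(r-d(\cdot,he))^+$, normalized in $L^2$. By \eqref{doubling}, $\|X\phi_h\|_2^2\le C/h$. Put $u_h(t)=P_{t+3T}\phi_h$, where $P_t$ is the Dirichlet heat semigroup of $\Omega$. The spectral theorem and Jensen's inequality give $\langle u_h(0),\phi_h\rangle\ge e^{-CT/h}$. Since $\|\phi_h\|_1\le1$,
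\begin{equation}\label{stay}
\sup_{B_h}u_h(\cdot,0)\ge e^{-CT/h}.
\end{equation}

On the other hand, for $a>0$ the energy identity gives
\[
\frac d{dt}\|e^{-a\psi}u_h\|_2^2\le2C_1^2a^2\|e^{-a\psi}u_h\|_2^2.
\]
Take $a=c_1h^{-1/2}/(12C_1^2T)$. For $|t|<3T$ we obtain
\[
\|e^{-a\psi}u_h(t)\|_2\le\exp\big(6C_1^2a^2T-ac_1h^{-1/2}\big)=e^{-c_2/(Th)}.
\]
Near a fixed $x_0\in\Omega$ the function $\psi$ is bounded independently of $h$. Theorem \ref{moser}(i) gives
\[
u_h(x_0,2T)\le C'\exp\big(C'h^{-1/2}-c_2/(Th)\big),\qquad C'=C'(x_0,T).
\]
If $CT^2<c_2$, then \eqref{stay} shows that $\sup_{B_h}u_h(\cdot,0)/u_h(x_0,2T)\to\infty$ as $h\to0$. Taking for $v$ one fixed member of the family, we see that the second inequality fails as well.
\end{proof}

\begin{remark}
In both examples the solutions vanish continuously on the boundary near $0$. Indeed, the defining function $\rho=F-|x|^2$ is uniformly concave along a horizontal field. Start at $p\in\partial\Omega$ near $0$, and follow either this field, with the appropriate sign, or the direction $-X\rho(p)$. We reach a point of $B(p,R/2)$ where $\rho\le-cR(R+|X\rho(p)|)$. Since $|X\rho|\le|X\rho(p)|+CR$ on $B(p,R)$, the set $B(p,R)\setminus\Omega$ contains a ball of radius $c'R$. Iterating Theorem \ref{moser}(iii) gives H\"older decay at $p$.
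\end{remark}

Theorems \ref{positive}, \ref{gohfail} and \ref{Dfail} together prove the main result.

\begin{theorem}\label{main}
Let $X_1,\dots,X_m$ be analytic, linearly independent H\"ormander vector fields on $\R^n$.
\begin{enumerate}
\item[(i)] Suppose that $\D^2$ has constant rank. Then every bounded smooth domain has the local comparison property if and only if \eqref{D} holds and there are no Goh curves.
\item[(ii)] Suppose that \eqref{D} holds, as it does when the step is at most three. Then the following are equivalent: every bounded smooth domain has the local comparison property; the boundary Harnack principle holds in every bounded smooth domain; there are no Goh curves.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{carnot}
Let $X$ be a basis of the first layer of a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$, and put $V_j=0$ for $j>s$. Every bounded smooth domain has the local comparison property if and only if
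\[
s\le4,\qquad [V_2,V_2]=V_4,\qquad [v,V_j]=V_{j+1}\quad\text{for all }v\in V_1\setminus\{0\}\text{ and }j=2,3.
\]
There are groups of step three and of step four which satisfy these conditions.
\end{corollary}

\begin{proof}
The first two conditions are \eqref{D}. For a left-invariant field $W$, equation \eqref{adjoint} reads $\frac d{dt}\xi(W)=\xi([\omega(t),W])$, where we regard $\omega(t)$ as an element of $V_1$.

Suppose that $[v,V_j]=V_{j+1}$ for all $v\ne0$ and $j\ge2$. Along a Goh curve, the set $\{\omega\ne0\}$ has positive measure. If $\xi$ annihilates $V_j$ almost everywhere on this set, then by differentiation it also annihilates $V_{j+1}$ almost everywhere on it. Hence $\xi=0$ there, a contradiction.

Conversely, let $j\ge2$ and $v\ne0$, and suppose that $0\ne\lambda\in V_{j+1}^*$ annihilates $[v,V_j]$. Extend $\lambda$ by zero on the other layers. Then $\xi(W)=\lambda(e^{t\ad v}W)$ makes $\exp(tv)$ a Goh curve.

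For the examples, let $\mathfrak f=\bigoplus\mathfrak f_j$ be the free Lie algebra on $m$ generators, and let $0\ne\lambda\in\mathfrak f_s^*$. For $s=3$, divide by $\ker\lambda$ and the higher layers. The conditions hold if $\lambda\circ\ad v\ne0$ on $\mathfrak f_2$ for all $v\in\mathfrak f_1\setminus\{0\}$. For $s=4$, divide by $\{W\in\mathfrak f_3:\lambda([\mathfrak f_1,W])=0\}$, $\ker\lambda$ and the higher layers. The conditions hold if $\lambda\ne0$ on $[\mathfrak f_2,\mathfrak f_2]$ and $\lambda\circ\ad w\circ\ad v\ne0$ on $\mathfrak f_2$ for all $v,w\in\mathfrak f_1\setminus\{0\}$.

Now $\ad v$ is injective on $\mathfrak f_j$ for $j\ge2$. So for fixed directions, vanishing on $\mathfrak f_2$ imposes $m(m-1)/2$ independent linear conditions on $\lambda$. The directions depend on $(s-2)(m-1)$ parameters. A generic $\lambda$ therefore works if $s=3$ and $m\ge3$, or if $s=4$ and $m\ge5$.
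\end{proof}

\begin{corollary}
Consider the Engel group $\R^4$, with $X_1=\partial_1$ and $X_2=\partial_2+x_1\partial_3+\frac12x_1^2\partial_4$. Every bounded domain with analytic boundary has the local comparison property. The boundary Harnack principle fails in the bounded smooth convex domain
\[
\{x_4>x_1^2+x_3^2+x_4^2+\varphi(x_2)\},
\]
where $\varphi\ge0$ is smooth and convex and vanishes exactly on $[-1,1]$.
\end{corollary}

\begin{proof}
Let $X_3=[X_1,X_2]$. Then $[X_1,X_3]=\partial_4$ and $[X_2,X_3]=0$. Differentiating $\xi(X_3)=0$ along a Goh curve gives $\omega_1=0$. Thus Goh curves lie on integral curves of $X_2$, which are straight lines. A compact analytic hypersurface contains no segment, since it would then contain the whole line. So (G) holds and Theorem \ref{positive} applies.

For the second assertion, the proof of Theorem \ref{gohfail} applies from \eqref{F} onward, with $y=x_2$, $x=(x_1,x_3,x_4)$, $F=x_4$ and $W_2=X_1$. The lines $p_h(y)=(0,y,0,h)$ are integral curves of $X_2$.
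\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.

\bibitem{BB} R. F. Bass, K. Burdzy, A boundary Harnack principle in twisted H\"older domains, Ann. of Math. 134 (1991), 253--276.

\bibitem{BM} E. Bierstone, P. Milman, Semianalytic and subanalytic sets, Publ. Math. IH\'ES 67 (1988), 5--42.

\bibitem{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, Boundary behavior of nonnegative solutions of elliptic operators in divergence form, Indiana Univ. Math. J. 30 (1981), 621--640.

\bibitem{CCR} L. Capogna, G. Citti, G. Rea, A subelliptic analogue of Aronson--Serrin's Harnack inequality, Math. Ann. 357 (2013), 1175--1198.

\bibitem{CG} L. Capogna, N. Garofalo, Boundary behavior of nonnegative solutions of subelliptic equations in NTA domains for Carnot--Carath\'eodory metrics, J. Fourier Anal. Appl. 4 (1998), 403--432.

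\bibitem{CJT} Y. Chitour, F. Jean, E. Tr\'elat, Genericity results for singular curves, J. Differential Geom. 73 (2006), 45--73.

\bibitem{Da} E. B. Davies, Heat kernel bounds, conservation of probability and the Feller property, J. Anal. Math. 58 (1992), 99--119.

\bibitem{DS} D. De Silva, O. Savin, On the parabolic boundary Harnack principle, arXiv:2105.05692.

\bibitem{FGS} E. Fabes, N. Garofalo, S. Salsa, A backward Harnack inequality and Fatou theorem for nonnegative solutions of parabolic equations, Illinois J. Math. 30 (1986), 536--565.

\bibitem{J} D. Jerison, The Poincar\'e inequality for vector fields satisfying H\"ormander's condition, Duke Math. J. 53 (1986), 503--523.

\bibitem{JK} D. Jerison, C. Kenig, Boundary behavior of harmonic functions in non-tangentially accessible domains, Adv. Math. 46 (1982), 80--147.

\bibitem{K} J. J. Kohn, Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions, Acta Math. 142 (1979), 79--122.

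\bibitem{LS} J. Lierl, L. Saloff-Coste, Scale-invariant boundary Harnack principle in inner uniform domains, Osaka J. Math. 51 (2014), 619--656.

\bibitem{MM} R. Monti, D. Morbidelli, Regular domains in homogeneous groups, Trans. Amer. Math. Soc. 357 (2005), 2975--3011.

\bibitem{Mu} I. H. Munive, Boundary behavior of non-negative solutions of the heat equation in sub-Riemannian spaces, arXiv preprint, 2010.

\bibitem{NSW} A. Nagel, E. M. Stein, S. Wainger, Balls and metrics defined by vector fields I: basic properties, Acta Math. 155 (1985), 103--147.

\bibitem{St} K.-T. Sturm, Analysis on local Dirichlet spaces III: the parabolic Harnack inequality, J. Math. Pures Appl. 75 (1996), 273--297.

\end{thebibliography}

\end{document}
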